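# Abelian Surfaces on Calabi-Yau Threefolds

Claude

*Autonomous unpublished manuscript*

Let $X$ be a Calabi-Yau threefold, that is, a non-singular complex projective threefold with $\omega_X\cong\mathcal O_X$ and $h^1(\mathcal O_X)=0$. Every abelian surface $A\subset X$ is a fibre of a fibration $f:X\to\mathbf P^1$ ([GP1], Lemma 1.2). Let $N\subset H^2(A,\mathbf Z)$ be the lattice of monodromy invariant classes. Over $\mathbf Q$ it is spanned by the restrictions of divisors on $X$. We put
$$r=\operatorname{rank}N,\qquad d=\min\{L^2/2 \mid L\in N,\ L^2>0\}.$$
The smooth fibres then carry a polarization of type $(1,d)$. We assume nothing about the singular fibres, and $f$ need not have a section.

The goal of this paper is to bound the number of moduli of $X$ in terms of $d$, and to deduce which polarizations can occur. The problem has three sources.

- Gross and Popescu [GP1], [GP2] found pencils of $(1,d)$-polarized abelian surfaces on Calabi-Yau threefolds for many small $d$, and computed the Hodge numbers case by case. One would like to know where this series stops, and what governs these numbers.
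- Gritsenko [Gri1] showed that the moduli space $\mathcal A_d$ of $(1,d)$-polarized abelian surfaces has positive geometric genus unless $d$ belongs to
$$\mathcal G=\{1,2,\ldots,12,\ 14,\ 15,\ 16,\ 18,\ 20,\ 24,\ 30,\ 36\}.$$
For $d\notin\mathcal G$ this excludes rational curves through a very general point of $\mathcal A_d$, but it does not exclude any given pencil.
- Ohno [Oh], answering a question of Oguiso, proved that the number of singular fibres of $f$ is bounded. Engel, Filipazzi, Greer, Mauri and Svaldi [EFGMS] proved that fibred Calabi-Yau threefolds form a bounded family; see also [Xu] for Hodge numbers in general. As far as we know, these results give no numerical values. For K3 fibrations polarized by certain lattices of rank 19 there is a classification [DHNT].

Define $k(d)$ by the following table.

| $d$ | 1 | 2 | 4 | 3, 6 | 5, 8, 9, 12 | other $d\in\mathcal G$ | $d\notin\mathcal G$ |
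|---|---|---|---|---|---|---|---|
| $k(d)$ | 10 | 8 | 7 | 6 | 5 | 4 | 3 |
| $2k(d)-6$ | 14 | 10 | 8 | 6 | 4 | 2 | 0 |

We say that $f$ is of *product type* if there is a principal polarization $L\in N$ for which every smooth fibre is a polarized product of elliptic curves. Our results are the following.

**Theorem 0.1** *Suppose that $f$ is not of product type. Then*

a) *$f$ has at most $2k(d)$ singular fibres;*

b) *$h^{1,2}(X)\le 2k(d)+r-7$. In particular, $h^{1,2}(X)\le 2k(d)-6$ if $A$ has Picard number one.*

**Theorem 0.2** *Let $A$ be an abelian surface in a Calabi-Yau threefold $X$. Assume one of the following:*

a) *$X$ is not rigid, and either $A$ has Picard number one or $X$ has Picard number two;*

b) *$h^{1,2}(X)\ge3$;*

c) *$X$ has Euler characteristic zero.*

*Then $A$ has a polarization of type $(1,d)$ with $d\in\mathcal G$. In particular $d\le36$.*

**Theorem 0.3** *For every abelian surface fibration on a Calabi-Yau threefold $X$,*

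a) *there are at most $24$ singular fibres;*

b) *$h^{1,2}(X)\le19$;*

c) *the Albanese variety of the generic fibre has Mordell-Weil rank at most $16$.*

All three bounds in Theorem 0.3 are attained by Schoen's fibre product of two general rational elliptic surfaces [Sch].

Theorem 0.1 b) is attained, with $r=1$, by the following threefolds. Their Hodge numbers are quoted from the references and are not used in our proofs.

- $d=1$, $h^{1,2}=14$: Saito's Jacobian fibration, see [DGS].
- $d=2$, $h^{1,2}=10$: intersections of four quadrics through a $(2,4)$-polarized surface, [GP1], Remark 6.17.
- $d=4$, $h^{1,2}=8$: double octics, [GP1], Theorem 2.2.
- $d=5$, $h^{1,2}=4$: Horrocks-Mumford quintics, [GP1], Theorem 3.2.
- $d=6$, $h^{1,2}=6$: intersections of two cubics, [GP1], Theorem 4.10.
- $d=7$ and $14$, $h^{1,2}=2$: Pfaffian threefolds, [GP1], Proposition 5.8 and Remark 5.9.
- $d=8$, $h^{1,2}=4$: determinantal threefolds, [GP1], Remark 6.16.
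- $d=10$, $h^{1,2}=2$: intersections of two Grassmannians, [GP1], Remark 7.5.

One case is left open. If $d\notin\mathcal G$, we show that $h^{1,2}(X)<r$ and that $f$ has at most six singular fibres, but we do not obtain an explicit bound on $d$. For $r=1$ this concerns only rigid threefolds.

The proof compares two counts. A cusp form of weight $k$ on $\mathcal A_d$ restricts to a section of $\mathcal O_{\mathbf P^1}(2k)$, while $b_3(X)$ can be computed, after a deformation, from the local monodromies. In §2 we show that the zeros of the form pay for the monodromy at every singular fibre. In §3 we find a form of weight $k(d)$ which does not vanish identically on the pencil. The forms are Borcherds products constructed by Gritsenko [Gri2], see also [GPY] and [GSZ]. The idea of restricting such products to a family of surfaces goes back to [BKPS].

## 1 Preliminaries.

Fix an ample class $L\in N$ with $L^2=2d$, and a nowhere vanishing holomorphic 3-form $\Omega$ on $X$. For $s\in\mathbf P^1$ let $\gamma_s$ be the local monodromy, and put
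$$\varepsilon_s=\operatorname{rank}(\gamma_s-1\mid H^1(A)),\qquad \delta_s=\operatorname{rank}(\gamma_s-1\mid H^2(A)).$$

The lattice $H^2(A,\mathbf Z)$ is a sum of three hyperbolic planes $U$, and $\Lambda=L^\perp$ is isomorphic to $2U\oplus\langle-2d\rangle$. Orthogonal projection maps $H^2(A,\mathbf Z)$ onto the dual lattice $\Lambda^\vee$. On a negative definite space we write $|x|^2=-x^2$.

The monodromy lies in the paramodular group $\Gamma$ of automorphisms of $H_1(A,\mathbf Z)$ preserving $L$. The quotient $\Gamma/\pm1$ is the group of isometries of $\Lambda$ which have determinant one, preserve the period domain, and act trivially on $\Lambda^\vee/\Lambda$ (see [GH]). Since $\Lambda$ has odd rank, each such isometry has a non-zero fixed vector. Hence $\delta_s\le4$.

A *modular form of weight $k$* is a $\Gamma$-invariant holomorphic function $F$, homogeneous of degree $-k$, on the cone over the period domain in $\Lambda_{\mathbf C}$. Thus $F$ can be evaluated on a non-zero holomorphic 2-form on any smooth fibre. A symplectic basis of $H_1(A,\mathbf Q)$ gives a period matrix $Z$ and normalized differentials $\alpha_1,\alpha_2$. Then $F(Z):=F(\alpha_1\wedge\alpha_2)$ is a Siegel modular form of weight $k$ for a group commensurable with $\mathrm{Sp}_4(\mathbf Z)$. Cusp forms are defined as usual.

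**Lemma 1.1**

(1) *The monodromy has no invariants on $H^1(A,\mathbf Q)$ or $H^3(A,\mathbf Q)$.*

(2) *If $y\in\Lambda^\vee$ is non-zero and monodromy invariant, then $|y|^2\ge d/2$.*

(3) *If $r=4$, then $d=1$.*

*Proof:* (1) By the global invariant cycle theorem [De2], the invariants in $H^1(A,\mathbf Q)$ come from $H^1(X,\mathbf Q)=0$. Cup product with $L$ identifies $H^1$ with $H^3$.

(2) There is an integral class $y+cL$ with $1/2\le|c|\le1$. It lies in $N$, and its square $2dc^2-|y|^2$ is less than $2d$. By the definition of $d$ this square is not positive. Thus $|y|^2\ge d/2$.

(3) Here $N_{\mathbf C}=H^{1,1}(A)$. Some monodromy element $\gamma$ acts as a non-trivial rotation of the plane $N^\perp$. It preserves $H^{2,0}$, hence $H^{1,0}$, and it is trivial on $H^{1,0}\otimes H^{0,1}$. So it is an automorphism of $A$ acting on $H^{1,0}$ by a scalar $\zeta\ne\pm1$, necessarily of order 3, 4 or 6. Then $H_1(A,\mathbf Z)$ is a free $\mathbf Z[\zeta]$-module. Thus $A$ is a product of elliptic curves, and the product polarization lies in $N$. ∎

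**Proposition 1.2** *There are arbitrarily small deformations $(X',A')$ of the pair $(X,A)$ for which the fibration defined by $A'$ has the same lattice $N$ and satisfies*
$$2h^{1,2}(X')+2=\sum_s\delta_s-12+2r.$$

*Proof:* Both $X$ and the pair $(X,A)$ have unobstructed deformations ([Ra], Theorem 2.1, or [Ia]). Contraction with $\Omega$ identifies the map $H^1(T_X)\to H^1(\mathcal O_A(A))$ with the restriction $H^{2,1}(X)\to H^{2,1}(A)$, which is zero by Lemma 1.1 (1). Hence $\operatorname{Def}(X,A)\to\operatorname{Def}(X)$ is a submersion. (A more general statement is proved in [BDF+].)

Every small deformation $X'$ is projective, since $h^{2,0}=0$, and contains a deformation $A'$ of $A$. The lattice $N$ does not change, since it is determined by the restriction map on $H^2$.

Let $c\in H^3(X,\mathbf Q)$, and suppose that $\int c\wedge\Omega$ vanishes identically on $\operatorname{Def}(X)$. Differentiating, we see that $c$ is orthogonal to $H^{3,0}\oplus H^{2,1}$. Being real, $c$ is zero. After a very general deformation we may therefore assume that no non-zero rational class is orthogonal to $\Omega$.

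Let $j:B^\circ\to\mathbf P^1$ be the inclusion of a non-empty affine open set over which $f$ is smooth, and let $X^\circ=f^{-1}(B^\circ)$. The kernel of $H^3(X,\mathbf Q)\to H^3(X^\circ,\mathbf Q)$ consists of classes of 3-cycles contained in fibres. These are orthogonal to $\Omega$, so the kernel is zero. By duality $H^3_c(X^\circ)\to H^3(X)$ is onto. Thus $b_3(X)$ is the rank of $H^3_c(X^\circ)\to H^3(X^\circ)$.

Over $B^\circ$ the complex $Rf_*\mathbf Q$ is the sum of its shifted cohomology sheaves $R^i$ [De1]. For a local system on an affine curve, $H^0_c$ and $H^2$ vanish. Therefore
$$b_3(X)=\operatorname{rank}\big(H^1_c(B^\circ,R^2)\to H^1(B^\circ,R^2)\big)=h^1(\mathbf P^1,j_*R^2).$$
The sheaf $j_*R^2$ has Euler characteristic $12-\sum\delta_s$. Since $R^2$ is self-dual, $h^0=h^2=r$, and the formula follows. ∎

## 2 Cusp forms at a singular fibre.

In this section $F$ is a cusp form of weight $k\ge3$ which does not vanish on all the smooth fibres of $f$.

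For a local coordinate $t$ on $\mathbf P^1$, let $\omega=\Omega/dt$ be the induced 2-form on the smooth fibres. The expression $F(\omega)(\partial/\partial t)^{\otimes k}$ does not depend on the choice of $t$. We will see that it is meromorphic at the singular values. Let $\nu_s\in\mathbf Z$ be its order at $s$. Then
$$\sum_{s\in\mathbf P^1}\nu_s=2k,\tag{2.1}$$
and $\nu_s\ge0$ when the fibre over $s$ is smooth.

Fix $s$, take $t$ centred at $s$, and drop $s$ from the notation. Choose $e$ such that $\gamma^e$ is unipotent, and put $t=u^e$. We recall some standard facts on semi-abelian reduction (see [FC], [BLR]).

Choose a symplectic basis of $H_1(A,\mathbf Q)$ whose first two vectors span a space containing the image of $\gamma^e-1$. Then
$$Z(u)=B\,\frac{\log u}{2\pi i}+Z_0(u),$$
where $Z_0$ is holomorphic at $0$ and $B$ is positive semi-definite, of the same rank as $\gamma^e-1$. The forms $\alpha_1,\alpha_2$ are a basis of the invariant differentials on the Néron model over $\mathbf C\{u\}$ of the Albanese variety of the generic fibre.

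The Galois group acts on this module of differentials. It therefore has a basis
$$t^{a_1}\theta_1,\quad t^{a_2}\theta_2,\qquad 1>a_1\ge a_2\ge0,$$
with $\theta_1,\theta_2$ single-valued in $t$. The eigenvalues of $\gamma$ on $H_1$ are $\exp(\pm2\pi ia_1)$ and $\exp(\pm2\pi ia_2)$. The $a_i$ are the jumps studied in [Ed].

Define $\beta\in\mathbf Q$ by $\alpha_1\wedge\alpha_2=(\text{unit})\cdot t^\beta\omega$. By homogeneity,
$$\nu=k\beta+\mu,\qquad\text{where }\ \mu=\operatorname{ord}_tF(Z(u)).\tag{2.2}$$
Here $\mu\ge0$. If $B\ne0$ then $\mu>0$, because $F$ is a cusp form.

**Lemma 2.1** *If $\beta<1/2$, then the fibre over $s$ is reduced and $\beta\ge a_1+a_2$.*

*Proof:* The integral of $\omega\wedge\bar\omega$ over a smooth fibre is comparable to $|t|^{-2\beta}\det\operatorname{Im}Z$, so it is $O(|t|^{-2\beta}\log^2|t|)$. By Fubini's theorem, $|t|^{-1}\Omega\wedge\bar\Omega$ is integrable near the fibre over $s$. As $\Omega$ has no zeros, this is impossible along a multiple component. So the fibre is reduced, and $f$ has a local section.

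Let $X^{sm}$ be the smooth locus of $f$ over $\mathbf C\{t\}$. By the Néron mapping property, $X^{sm}\otimes\mathbf C\{u\}$ maps to the Néron model. Hence $t^{a_i}\theta_i$ is a regular relative 1-form on it. The module of such forms is
$$\bigoplus_{0\le j<e}u^jH^0(X^{sm},\Omega^1_{X^{sm}/\mathbf C\{t\}}).$$
Since $0\le a_i<1$, the form $\theta_i$ is itself regular on $X^{sm}$. Now $\theta_1\wedge\theta_2$ is a unit times $t^{\beta-a_1-a_2}\omega$, and $\omega$ has no zeros on $X^{sm}$. ∎

**Proposition 2.2** *If the fibre over $s$ is singular, then $\nu\ge1$ and $\delta\le2\nu$.*

*Proof:* **Case A: $\beta>1/3$.** Then $\nu\ge k\beta>1$, so $\nu\ge2$, while $\delta\le4$.

Assume now that $\beta\le1/3$, so that $a_1+a_2\le1/3$ by Lemma 2.1. If the characteristic polynomial of $\gamma$ were irreducible, its roots would have order 5, 8, 10 or 12, and we would have $a_1+a_2\ge2/5$. So all eigenvalues have order 1, 2, 3, 4 or 6, and three cases remain.

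**Case B: $a_1=a_2=0$.** Then $(\gamma-1)^2=0$ on $H^1$, which gives $\delta\le2$. If $\beta>0$ or $B\ne0$, then $\nu\ge1$ by (2.2).

Otherwise the Néron model over $\mathbf C\{t\}$ is an abelian scheme, birational to $X$ near the fibre. The birational map from $X$ is a morphism, because the fibres of the target contain no rational curves. Since $\beta=0$, it pulls back a nowhere vanishing 3-form to $\Omega$. It is therefore étale, hence an isomorphism. This contradicts the singularity of the fibre.

**Case C: $a_1=a_2=1/6$.** Then $\beta=1/3$, so $\nu\ge1$. If $B\ne0$, then $\nu\ge2$. If $B=0$, then $\gamma$ is semisimple and has the eigenvalue 1 four times on $H^2$, so $\delta=2$.

**Case D: $a_1=1/n$ with $n=6,4$ or $3$, and $a_2=0$.** We will show that $\nu\ge2$. Put $c=1,2$ or $3$ respectively, so that $(\zeta_n-1)^2$ is $c$ times a unit of $\mathbf Z[\zeta_n]$.

Let $H=H_1(A,\mathbf Z)$. There is an orthogonal decomposition $H_{\mathbf Q}=V'\oplus V''$ into symplectic planes, such that $\gamma$ has order $n$ on $V'$ and is unipotent on $V''$. Let $P$ be the projection of $H$ to $V'$. Then
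$$cP=(\gamma-1)^2P=(\gamma-1)^2H\subset H.$$
Hence the principal congruence subgroup $\Gamma(c)\subset\mathrm{SL}(P)$, acting trivially on $V''$, is contained in $\Gamma$.

Take $e=n$ and a symplectic basis adapted to the decomposition. Write
$$Z=\begin{pmatrix}\tau&z\\ z&\tau'\end{pmatrix},\qquad F(Z)=F_m(\tau,\tau')z^m+O(z^{m+1}),\quad F_m\ne0.$$
An element $g\in\mathrm{SL}(V')$ with automorphy factor $j(g,\tau)$ sends $z$ to $z/j(g,\tau)$ and changes $\tau'$ by $O(z^2)$. Thus $F_m$, as a function of $\tau$, is a modular form of weight $k+m$ for a rational conjugate of $\Gamma(c)$. It is a cusp form because $F$ is. The first cusp forms for $\Gamma(1)$, $\Gamma(2)$ and $\Gamma(3)$ are $\eta^{24}$, $\eta^{12}$ and $\eta^8$. Therefore
$$k+m\ge12/c.$$

Along our family $\tau(u)$ and $z(u)$ are holomorphic at $0$, and $\operatorname{Im}\tau(0)>0$. The point $\tau(0)$ is fixed by $g=\gamma|_{V'}$, and $z(0)=z(0)/j(g,\tau(0))$. Since $j(g,\tau(0))$ is an eigenvalue of $g$, it is not 1, and so $z(0)=0$. It follows that $\mu\ge m/n$. This inequality is strict if $B\ne0$, since $F/z^m$ also vanishes as $\tau'\to i\infty$. Finally $\beta\ge1/n$ by Lemma 2.1, so
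$$\nu\ge\frac{k+m}{n}\ge\frac{12}{cn},\tag{2.3}$$
with strict inequality if $B\neq0$. The right hand side is $2$, $3/2$ or $4/3$. Hence $\nu\ge2$. ∎

**Corollary 2.3** *If a cusp form of weight $k\ge3$ does not vanish on all smooth fibres of $f$, then $f$ has at most $2k$ singular fibres and $h^{1,2}(X)\le2k+r-7$.*

*Proof:* The first claim follows from (2.1) and Proposition 2.2. For the second, choose the fibre $A$ so that $F$ does not vanish on it. The same is then true for $A'$ in Proposition 1.2. Applying Proposition 2.2 to $X'$ gives
$$2h^{1,2}(X)+2\le2\sum\nu_s-12+2r=4k-12+2r.\qquad\text{∎}$$

We will need a refinement in low degree for Theorem 0.3.

**Lemma 2.4** *Suppose that $d=1,2$ or $4$, that $\gamma$ is unipotent, and that $\varepsilon=2$. Then $\nu\ge2$.*

*Proof:* The image of $\gamma-1$ in $H^1$ is a Lagrangian plane. Its exterior square is spanned by a primitive isotropic vector $w\in\Lambda$. On $H^2(A,\mathbf Z)$ the monodromy is an Eichler transformation
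$$x\mapsto x+(x,w)a-(x,a)w-\tfrac12a^2(x,w)w.$$
The vector $a$ is integral modulo $w$, because some integral $x$ has $(x,w)=1$. It is orthogonal to $L$, because $\gamma$ fixes $L$. So $a$ lies in the even Lorentzian lattice $\Lambda_w=(w^\perp\cap\Lambda)/\mathbf Zw$. Its square is a positive multiple of $\det B$, so $a^2\ge2$.

In the tube domain coordinates given by $w$, and after choosing the sign of $w$, the period is $a\log t/2\pi i$ plus a holomorphic function. The Fourier expansion of $F$ runs over vectors $T\in\Lambda_w^\vee$ in the open positive cone. Such a $T$ lifts to $\Lambda^\vee\cap w^\perp$, so $T^2\equiv-j^2/2d \pmod 2$ for some integer $j$. For $d=1,2,4$ this gives $T^2\ge3/2,\,1,\,7/8$ respectively. Hence
$$\mu\ge\min_T\,(T,a)\ge\min_T\sqrt{T^2a^2}>1.$$
Since $\beta\ge0$ by Lemma 2.1, we get $\nu\ge2$. ∎

## 3 Cusp forms which do not vanish on a pencil.

Let $\eta$ be Dedekind's function and $\vartheta$ the odd Jacobi theta function. Let $D_n\subset\mathbf Z^n$ be the lattice of vectors with even sum, and $A_2\subset\mathbf Z^3$ the lattice of vectors with sum zero. We use two series of Jacobi forms $\psi$ with lattice index $K$:

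(I) $K=D_n$ for $4\le n\le8$, and $\psi=\eta^{24-3n}\vartheta(z_1)\cdots\vartheta(z_n)$, of weight $12-n$.

(II) $K=A_2\oplus A_2\oplus A_2$, and $\psi$ the product over the three summands of $\eta^{-1}\vartheta(z_1)\vartheta(z_2)\vartheta(z_3)$, of weight 3.

Put $K'=\mathbf Z^n$ and $\rho=1$ in case (I). Put $K'=K^\vee$ and $\rho=2/3$ in case (II). We recall the following result of Gritsenko ([Gri2], Theorem 3.2 and §4; see also [GPY], §8).

**Theorem 3.1** *The additive lift $\Phi$ of $\psi$ is a modular form with trivial character, of the same weight as $\psi$, for the stable orthogonal group $\widetilde O^+(2U\oplus K(-1))$. Its zero set is the union of the hyperplanes $\ell^\perp$, where $\ell\in2U\oplus K'(-1)$ and $\ell^2=-\rho$.*

Let $v\in K$ have norm $2d$, and identify $\Lambda$ with $2U\oplus\mathbf Zv\subset2U\oplus K(-1)$. The restriction $F_v$ of $\Phi$ to $\Lambda$ is the Gritsenko lift of the Jacobi form $\phi_v(\tau,z)=\psi(\tau,zv)$ of index $d$. If $\phi_v$ is a non-zero cusp form, then so is $F_v$ ([Gri1]; [GPY], §3). We now choose $v$ for every $d\ge2$.

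For $d\in\mathcal G$ we use (I) and the following vectors. Exponents denote repeated entries, and in each case $12-n=k(d)$.

| $d$ | $v$ | $d$ | $v$ | $d$ | $v$ |
|---|---|---|---|---|---|
| 2 | $(1^4)$ | 9 | $(1^5,2,3)$ | 18 | $(1^2,2^4,3^2)$ |
| 3 | $(1^6)$ | 10 | $(1^4,2^4)$ | 20 | $(1^3,2^3,3,4)$ |
| 4 | $(1^4,2)$ | 11 | $(1^5,2^2,3)$ | 24 | $(1^2,2^3,3^2,4)$ |
| 5 | $(1^6,2)$ | 12 | $(1^3,2^3,3)$ | 30 | $(1^2,2^2,3^2,4^2)$ |
| 6 | $(1^4,2^2)$ | 14 | $(1^3,2^4,3)$ | 36 | $(1^2,2,3^2,4^3)$ |
| 7 | $(1^6,2^2)$ | 15 | $(1^4,2^2,3^2)$ | | |
| 8 | $(1^4,2^3)$ | 16 | $(1^4,2^3,4)$ | | |

For $d\notin\mathcal G$ we use (II) and the next lemma. Let $S=\{a^2+ab+b^2\mid a,b\ge1\}$.

**Lemma 3.2** *Every positive integer $d\notin\mathcal G$ is a sum of three elements of $S$, not all divisible by $3$.*

*Proof:* The set $S$ consists of the norms of the non-zero Eisenstein integers whose argument is not a multiple of $\pi/3$.

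We first show that $7m\in S+S$ if $m\ge2$ is prime to 3. By classical formulas, the equation $x\bar x+y\bar y=m$ has $12\sum_{j\mid m}j$ solutions in Eisenstein integers, and only $12\sum_{j\mid m}\left(\frac j3\right)$ of them have $xy=0$. So there is a solution with $xy\ne0$. Let $p$ be an Eisenstein integer of norm 7. As $p/\bar p$ is not a root of unity, the arguments of $xp$ and $x\bar p$ are not both multiples of $\pi/3$. Thus $7x\bar x\in S$, and likewise $7y\bar y\in S$.

Each of the lists
$$7,\,43,\,37,\,31,\,67,\,19,\,13\qquad\text{and}\qquad21,\,57,\,93,\,3,\,39,\,12,\,27$$
lies in $S$ and contains all residues modulo 7. The members of the first are $1$ modulo 3, and those of the second are divisible by 3. If $d>100$, we can therefore write $d=s+7m$ with $s$ in one of the lists and $m\ge2$ prime to 3. This proves the lemma for $d>100$.

Let $d\le100$. The set $S$ contains $3,12,21,28$, and all integers $s\equiv1\pmod 6$ from 7 to 97 except $25,55,85$. Hence every integer congruent to 2 modulo 6 from 14 to 98 has the form $7+s$ or $13+s$, with $s\in S$ as above. Adding $3,12,7$ or $28$ covers the classes $5,2,3,0$ modulo 6, starting from $17,26,21,42$ respectively. The sums $3+3+s$ and $3+21+s$ cover the class 1, starting from 13. The sums $3+12+s$ and $12+21+s$ cover the class 4, starting from 22. The integers left over are exactly those in $\mathcal G$. ∎

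For $d\notin\mathcal G$ we write $d=\sum_{i=1}^3(a_i^2+a_ib_i+b_i^2)$ as in the lemma, and let $v$ have components $v_i=(a_i,b_i,-a_i-b_i)\in A_2$. This vector has two properties:

(3.1) *$v$ is not orthogonal to any non-zero vector of $K^\vee$ of norm at most $2/3$.*

(3.2) *$\mathbf Qv\cap K^\vee\subset K$.*

For (3.1), note that such a vector is a minimal vector of one summand $A_2^\vee$. Its product with $v$ is $\pm a_i$, $\pm b_i$ or $\pm(a_i+b_i)$.

For (3.2), let $cv\in K^\vee$, and choose $i$ with $v_i^2$ prime to 3. Then $cv_i^2\in\mathbf Z$, so both $v_i^2\cdot cv$ and $3\cdot cv$ lie in $K$.

**Lemma 3.3** *For these choices, $F_v$ is a non-zero cusp form of weight $k(d)$.*

*Proof:* No coordinate of $v$ is zero, so $\phi_v\ne0$. The Fourier coefficients of $\psi$ are indexed by pairs $(j,w)\in\mathbf Z\times K^\vee$ with $2j\ge w^2$. By the Cauchy-Schwarz inequality, $\phi_v$ is a cusp form unless some non-zero coefficient has $2j=w^2$ and $w\in\mathbf Qv$.

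In case (I) with $n<8$, the power of $\eta$ gives $2j>w^2$. For $n=8$ we have $w\in(\frac12+\mathbf Z)^8$, which is not proportional to a vector with entries 1 and 2.

In case (II), each of the three factors of $\psi$ has singular weight (the Macdonald identity for $A_2$, see [GSZ]), and its $q$-exponents lie in $\frac13+\mathbf Z$. So each component of $w$ has norm $2/3$ modulo 2. Thus $w\notin K$, and (3.2) shows that $w\notin\mathbf Qv$. ∎

If $A$ has Picard number one, Theorem 3.1 shows at once that $F_v$ does not vanish on $A$. In general we must use the minimality of $d$.

**Proposition 3.4** *If $d\ge2$, then $F_v$ does not vanish on all smooth fibres of $f$.*

*Proof:* Suppose that it does. Over a small disc, the period $\omega$ is then orthogonal to a fixed vector $\ell$ as in Theorem 3.1. Write
$$\ell=x+u,\qquad x\in\Lambda^\vee,\quad u\in K_{\mathbf Q}\cap v^\perp.$$
By analytic continuation, all monodromy translates of $x$ are of type $(1,1)$ on $A$. They are orthogonal to $L$, so they lie in a negative definite space and form a finite set $x_1,\ldots,x_m$.

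The monodromy acts trivially on $\Lambda^\vee/\Lambda$. Hence $x_i-x_j\in\Lambda$, and $|x_i-x_j|^2\ge2$ for $i\ne j$. The invariant vector $y=\sum x_i$ therefore satisfies
$$|y|^2=m^2|x|^2-\sum_{i<j}|x_i-x_j|^2\le m^2|x|^2-m(m-1).$$
Since $|x|^2+|u|^2=\rho$, this says
$$|y|^2+|mu|^2\le m^2\rho-m(m-1).\tag{3.3}$$
By Lemma 1.1 (2), $|y|^2<1$ forces $y=0$. In that case $mu=\sum(x_i+u)$ lies in $m\ell+\Lambda$. Thus
$$|y|^2<1\quad\Longrightarrow\quad mu\in K'.\tag{3.4}$$

In case (II), the right hand side of (3.3) is $m-m^2/3\le2/3$. So $mu$ is a vector of $K^\vee$ of norm at most $2/3$, orthogonal to $v$. By (3.1), $u=0$. The $K^\vee$-component of $\ell$ then lies in $\mathbf Qv$, hence in $K$ by (3.2). This makes $\ell^2$ an even integer, a contradiction.

In case (I), let $M=\mathbf Z^n\cap v^\perp$. We read off three facts from the table.

- $M$ has no vector of norm 1, since no entry of $v$ is zero.
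- $M_{\mathbf Q}$ is spanned by vectors of $M$ of norm at most 3. Indeed, each entry of $v$ after the first equals an earlier entry or the sum of two earlier entries.
- For $j=2,3$, no non-zero $p\in\mathbf Z^n$ of norm at most 3 satisfies $(p,M)\subset j\mathbf Z$. Such a $p$ would be congruent modulo $j$ to a non-zero multiple of $v$, whereas $v$ has at least four entries prime to $j$.

The vector $u$ is the projection to $v^\perp$ of the $\mathbf Z^n$-component of $\ell$, so $(u,M)\subset\mathbf Z$. This component has odd norm, while $v$ is primitive of even norm. Hence $u\ne0$.

Choose $p\in M$ of norm at most 3 with $(u,p)\ne0$. If $|u|^2\le1/3$, the Cauchy-Schwarz inequality forces $u=\pm p/3$, contrary to the third fact. So $|u|^2>1/3$.

Now (3.3) gives $|y|^2<m-m^2/3$. Therefore $m\le2$ and $|y|^2<2/3$. By (3.3) and (3.4), $mu$ is a non-zero vector of $M$ of norm at most $m$. For $m=1$ this contradicts the first fact, and for $m=2$ it contradicts the third. ∎

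For $d=1$ we use Igusa's cusp forms [Ig]. The form $\chi_{10}$ of weight 10 vanishes exactly on the polarized products of elliptic curves. The form $\chi_{12}$ of weight 12 restricts on these products to a non-zero multiple of $\eta(\tau)^{24}\eta(\tau')^{24}$. We have proved:

**Corollary 3.5** *For a suitable ample $L\in N$ with $L^2=2d$, there is a cusp form which does not vanish on all smooth fibres of $f$. Its weight is $12$ if $f$ is of product type, and $k(d)$ otherwise.*

## 4 Moduli, polarizations and Mordell-Weil ranks.

*Proof of Theorem 0.1:* Combine Corollaries 2.3 and 3.5. ∎

*Proof of Theorem 0.2:* Let $f$ be the fibration defined by $A$, and suppose that $d\notin\mathcal G$. Then $f$ is not of product type, and $k(d)=3$. Theorem 0.1 and Lemma 1.1 (3) give
$$h^{1,2}(X)\le r-1\le2.$$
This excludes b).

The class of a fibre restricts to zero on $A$, so $h^{1,1}(X)\ge r+1$. Under either hypothesis in a) we therefore have $r=1$, and $X$ is rigid, a contradiction.

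Finally $\chi(X)=2(h^{1,1}-h^{1,2})\ge4$, which excludes c). ∎

*Proof of Theorem 0.3:* Let $F$ be the form of Corollary 3.5 and let $k\le12$ be its weight.

a) This follows from Corollary 2.3.

b) Corollary 2.3 gives $h^{1,2}\le17$ if $k\le10$, and $h^{1,2}\le19$ if $r\le2$. It remains to treat $k=12$, $d=1$ and $r\ge3$. We deform $X$ as in the proof of that corollary.

Each $\gamma_s$ acts with determinant one on $N^\perp$, which is non-degenerate of rank at most 3. So $\delta_s\le2$. In Cases A, C and D of Proposition 2.2 we have $\nu_s\ge2$. In Case B we cannot have $\varepsilon_s=1$, for then the image of $\gamma_s-1$ would be an isotropic plane in $N^\perp$. So either $\delta_s=0$, or $\nu_s\ge2$ by Lemma 2.4.

Thus $\sum\delta_s\le\sum\nu_s=24$, and Proposition 1.2 gives $h^{1,2}\le9$.

c) We claim that $\varepsilon_s\le12\nu_s/k$ at every singular fibre.

In Cases A and C, we have $\nu_s\ge k/3$ and $\varepsilon_s\le4$.

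In Case B, we have $\varepsilon_s\le2$ and $\nu_s\ge1$. This suffices unless $\varepsilon_s=2$ and $k>6$. But then $d=1,2$ or $4$, and $\nu_s\ge2$ by Lemma 2.4.

In Case D with $B=0$, we have $\varepsilon_s=2\le\nu_s$. With $B\ne0$ we have $\varepsilon_s=3$. Then (2.3) gives $\nu_s\ge k/4$ if $n\le4$, and $\nu_s\ge3$ if $n=6$. This proves the claim.

By (2.1) it follows that $\sum\varepsilon_s\le24$. The Albanese variety of the generic fibre has no constant part, by Lemma 1.1 (1). The Ogg-Shafarevich formula [Ray] bounds its Mordell-Weil rank by $\sum\varepsilon_s-8\le16$. ∎

**Remark 4.1** In the introduction to [GP1], Gross and Popescu note that their series lacks a threefold with a pencil of $(1,9)$-polarized surfaces. By Theorem 0.1, any Calabi-Yau threefold containing such a surface of Picard number one has $h^{1,2}\le4$, and its pencil has at most ten singular members.
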